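\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Hom}{Hom}
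\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Modular branching multiplicities, $p$-curvature and coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H\subset G$ be connected linear algebraic groups in large characteristic $p$, with Lie algebras $\h\subset\g$. Neither group has to be reductive. We prove relative forms of the two Kac--Weisfeiler conjectures, in which dimensions of modules are replaced by branching multiplicities.

The largest dimension of $\Hom_\h(L',L)$, for simple modules $L$ and $L'$, lies between $p^c$ and $Cp^c$. Here $C$ does not depend on $p$, and $c$ is given by an explicit formula in terms of coadjoint orbits. Moreover, every composition multiplicity in the restriction of a module with $p$-character $\chi$ is divisible by a power of $p$ given by the same formula at the point $\chi$.

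For reductive $G$, it follows that the dimensions of $\h$-invariants in simple $\g$-modules are bounded independently of $p$ exactly when $G/H$ is spherical.
\end{abstract}

\section{Introduction}

The subject of this paper is the size of multiplicities in representations of modular Lie algebras. We determine the order of magnitude of the largest multiplicity, and we find a power of $p$ dividing all composition multiplicities. Both answers are dimension counts on coadjoint orbits.

We begin with the corresponding statements for dimensions. Let $k$ be an algebraically closed field of characteristic $p>0$ and $\g$ the Lie algebra of a connected linear algebraic group $G$ over $k$. A simple $\g$-module $L$ is finite dimensional and has a $p$-character $\chi\in\g^*$, that is, $x^p-x^{[p]}$ acts by $\chi(x)^p$ for all $x\in\g$. In large characteristic, the conjectures of Kac and Weisfeiler \cite{KW} read as follows.
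\begin{enumerate}
\item The largest dimension of a simple module is $p^d$, where $2d$ is the largest dimension of a coadjoint orbit.
\item The dimension of $L$ is divisible by $p^{\frac12\dim G\chi}$.
\end{enumerate}
The second was stated for reductive groups, where it is a theorem of A.~Premet \cite{Pr}. V.~Kac later proposed it for all algebraic groups (see \cite{CT}). The first was proved in large characteristic by Martin--Stewart--Topley and Tikaradze \cite{MST}, after the work of Premet--Skryabin \cite{PS}. The recent preprint \cite{Sim} treats both questions for general restricted Lie algebras.

A dimension is a multiplicity for the trivial subgroup. For other subgroups $H$, a good deal is known outside the modular setting. Kobayashi--Oshima \cite{KO} showed that a homogeneous space of a real reductive group has uniformly bounded multiplicities if and only if its complexification is spherical. For complex representations of finite reductive groups, uniform bounds on spherical spaces are due to Aizenbud--Avni \cite{AA} and Shechter \cite{Sh}.

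These results lead to three questions about a pair $\h\subset\g$ in characteristic $p$. How large can the multiplicities be? Which power of $p$ divides them? Does sphericity still characterize their boundedness? We have not seen these questions stated as conjectures, and we know of no earlier general answer, even for $G=\GL_n$. We answer them for arbitrary pairs in large characteristic. The next definition makes the word `large' precise.

\begin{definition}
A pair $(G,H)$ of connected closed subgroups $H\subset G\subset\GL_N(k)$ is called \emph{$N$-bounded} if each group is the zero set in $\GL_N(k)$ of polynomials of degree at most $N$ in the matrix entries.
\end{definition}

For instance, the reductions modulo $p$ of a fixed pair of complex groups are $N$-bounded for an $N$ independent of $p$.

We first consider the multiplicity $\dim L^\h$ with which $L$ occurs as a quotient of $U(\g)\otimes_{U(\h)}k$. Put
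\begin{equation}\label{eq:c}
c(G/H):=\max_{\OO}\Bigl(\dim(\OO\cap\h^\perp)-\tfrac12\dim\OO\Bigr),
\end{equation}
where $\OO$ runs over the coadjoint orbits of $G$ meeting $\h^\perp$. The orbit $\{0\}$ shows that $c(G/H)\ge0$.

\begin{theorem}\label{thm:Induction}
For each $N$ there exist constants $p_0$ and $C$ such that every $N$-bounded pair $(G,H)$ in characteristic $p>p_0$ satisfies
\[
p^{c(G/H)}\le\max_L\dim L^\h\le C\cdot p^{c(G/H)},
\]
where $L$ runs over all simple $\g$-modules.
\end{theorem}

We turn to restrictions. For $\chi\in\g^*$ with restriction $\eta=\chi|_\h$, put
\[
Z_\chi:=\{\xi\in G\chi:\xi|_\h\in H\eta\},\qquad
c(\chi):=\dim_\chi Z_\chi-\tfrac12(\dim G\chi+\dim H\eta).
\]
Here $\dim_\chi$ is the local dimension at $\chi$. Let $c(G,H)$ be the maximum of $c(\chi)$ over $\g^*$.

\begin{theorem}\label{thm:Restriction}
For each $N$ there exist constants $p_0$ and $C$ such that every $N$-bounded pair $(G,H)$ in characteristic $p>p_0$ satisfies
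\[
p^{c(G,H)}\le\max_{L,L'}\dim\Hom_\h(L',L)\le C\cdot p^{c(G,H)},
\]
where $L$ and $L'$ run over all simple modules of $\g$ and $\h$, respectively.
\end{theorem}

By duality the same holds for $\Hom_\h(L,L')$. The constant $C$ cannot be replaced by $1$ (Example \ref{ex:constant}). In contrast with the case $H=\{e\}$, the maximum $c(G,H)$ need not be attained at a generic $\chi$ (Example \ref{ex:special}).

Our third theorem is the relative form of the second conjecture. We write $v_p$ for the $p$-adic valuation, with $v_p(0)=\infty$.

\begin{theorem}\label{thm:Divisibility}
For each $N$ there exists $p_0$ with the following property. Let $(G,H)$ be an $N$-bounded pair in characteristic $p>p_0$, and $L$ a finite-dimensional $\g$-module with $p$-character $\chi$. Then the composition multiplicity of any simple $\h$-module $L'$ in $L$ satisfies
\[
v_p\bigl([L|_\h:L']\bigr)\ge c(\chi).
\]
\end{theorem}

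No genericity is assumed for $\chi$. For $H=\{e\}$ the theorem is statement 2 above. That case is not new, and for reductive groups Premet's theorem holds under a far weaker condition on $p$. In all three theorems $p_0$ and $C$ come from a compactness argument, and we give no explicit values.

When $G$ is reductive, the \emph{complexity} of $G/H$ is the smallest codimension of an orbit of a Borel subgroup. The space $G/H$ is \emph{spherical} if its complexity is zero.

\begin{corollary}\label{cor:Spherical}
In Theorem \ref{thm:Induction}, suppose that $G$ is reductive, and enlarge $p_0$ if necessary. Then $c(G/H)$ is the complexity of $G/H$. In particular:
\begin{enumerate}
\item if $G/H$ is spherical, then $\dim L^\h\le C$ for every simple $\g$-module $L$;
\item otherwise $\dim L^\h\ge p$ for some simple $\g$-module $L$.
\end{enumerate}
\end{corollary}

Here is an outline of the proofs. Both bounds come from comparing the Hilbert function of a module over a ring of differential operators with its size over the center.

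For the upper bound, we attach to $\chi$ a solvable subgroup $P$ such that $\chi+\p^\perp$ meets only finitely many orbits, each in at most half its dimension. Matrix coefficients embed $L^\h$ in the solution space of a system of differential equations on $G$. The $p$-support of this system has dimension at most $\dim G+c(G/H)$, and this bounds the number of solutions.

For the lower bound and the divisibility, we twist $L$ by elements of $G$. The multiplicity spaces of the twists carry a connection with scalar $p$-curvature. From the product of this connection with its dual we build a module over a Weyl algebra. Its Bernstein degree is an integer, and this forces a power of $p$ to divide the multiplicity.

Several ingredients have a history. The quantity in \eqref{eq:c} is used, for nilpotent orbits of reductive groups, by Aizenbud--Gourevitch \cite{AG}. Real analogues of the sets $Z_\chi$ govern the branching laws of nilpotent Lie groups \cite{CG}. The construction of $P$ is the usual induction of the orbit method, as in Dixmier \cite{Di} and Duflo \cite{Du}, and solvable subalgebras subordinate to $\chi$ are also the tool of \cite{MST}. The comparison of Bernstein degrees with ranks over the center appears in the work of Kontsevich \cite{Ko} and Bitoun \cite{Bi} on holonomic modules. Bezrukavnikov--Losev \cite{BL} relate Gelfand--Kirillov dimensions to the dimensions of modular simple modules. Finally, our passage from connections to Weyl algebra modules is an explicit form of the relation between differential operators and the canonical $1$-form found by Bezrukavnikov--Braverman \cite{BB}.

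Section 2 sets up the passage between large characteristic and characteristic zero. Section 3 contains the geometry of coadjoint orbits. We prove the upper bound in Section 4 and the divisibility of generic multiplicities in Section 5. The main theorems are deduced in Section 6, which ends with examples.

\subsection*{Notation and convention}

Algebraic groups are linear and reduced, and their Lie algebras are denoted by the corresponding German letters. The coadjoint action is written $g\xi$. For a subspace $\lie a\subset\g$, its annihilator in $\g^*$ is $\lie a^\perp$. The degree of an affine variety is the degree of its projective closure.

We denote by $U_\chi(\g)$ the reduced enveloping algebra with $p$-character $\chi$. It has dimension $p^{\dim\g}$ and is free over $U_{\chi|_\h}(\h)$. If $(\rho,L)$ is a $U_\chi(\g)$-module and $g\in G$, then $L^g$ denotes the same space with the action $y\mapsto\rho(\Ad(g^{-1})y)$. Its $p$-character is $g\chi$.

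\section{Specialization}\label{sect:Specialization}

This section recalls the standard device which makes our constants depend only on $N$.

Let $(k_i)_{i\ge1}$ be algebraically closed fields with characteristics $p_i\to\infty$. Fix a non-principal ultrafilter on the index set; `for almost all $i$' refers to it. The ultraproduct $\KK$ of the $k_i$ is an algebraically closed field of characteristic zero.

A finitely generated subring $R\subset\KK$ is finitely presented. Hence a choice of representatives of its generators gives homomorphisms $R\to k_i$ for almost all $i$. Any finite collection of varieties, morphisms and vectors over $\KK$ is defined over some such $R$. We call its base change to $k_i$ its \emph{specialization}, and indicate it by the subscript $i$. We are free to enlarge $R$, in particular to invert a non-zero element.

We use the following consequences of generic freeness and of the constructibility theorems \cite[\S\S6.9, 8, 9]{EGA}.

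\begin{fact}\label{fact:Specialization}
For almost all $i$, specialization preserves smoothness, reducedness, the decomposition into irreducible components, dimensions and degrees of varieties, closures of images, and degrees of dominant generically finite morphisms. For finitely many families of varieties over a common base, it also preserves the set of tuples of fiber dimensions which occur.
\end{fact}

Suppose that an $N$-bounded pair $(G_i,H_i)$ is given over each $k_i$. We may use a bounded number of defining equations. Their coefficients define elements of $\KK$, and hence algebraic groups $H\subset G\subset\GL_N(\KK)$. By Fact \ref{fact:Specialization} these are connected, and for almost all $i$ they specialize to $(G_i,H_i)$, together with their Lie algebras. We call $(G,H)$ the \emph{limit} of the sequence. In the same way, a sequence $\chi_i\in\g_i^*$ has a limit $\chi\in\g^*$.

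The functions $\xi\mapsto\dim G\xi$ and $\xi\mapsto\dim(G\xi\cap\h^\perp)$ are determined by the dimensions of $\{g:g\xi=\xi\}$ and $\{g:g\xi\in\h^\perp\}$. Therefore
\begin{equation}\label{eq:cLimit}
c(G_i/H_i)=c(G/H)\quad\text{for almost all }i.
\end{equation}

\section{Coadjoint orbits}

Throughout this section the base field is algebraically closed of characteristic zero, and $G$ is connected.

\subsection{Reductive groups}

Assume that $G$ is reductive, and identify $\g$ with $\g^*$ by a non-degenerate invariant form. Let $\calB$ be the variety of Borel subalgebras and $\nu:=\dim\calB$. For $\lie b\in\calB$ we have $\lie b^\perp=[\lie b,\lie b]$.

\begin{fact}[{\cite{St}, \cite[Chapter 3]{CGi}}]\label{fact:Springer}
Let $\OO$ be an orbit in $\g$ and $\lie b\in\calB$.
\begin{enumerate}
\item The set $\OO\cap\lie b$ lies in finitely many cosets of $\lie b^\perp$, and each coset of $\lie b^\perp$ in $\lie b$ meets finitely many orbits.
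\item The variety of Borel subalgebras containing a given $\xi\in\OO$ has dimension $\nu-\frac12\dim\OO$. Equivalently, $\dim(\OO\cap\lie b)=\frac12\dim\OO$.
\end{enumerate}
\end{fact}

The second statement is usually given for nilpotent orbits; the general case follows by the Jordan decomposition. The next lemma is known to experts (cf.\ \cite{AG}).

\begin{lemma}\label{lem:Complexity}
For any connected closed subgroup $H$, the number $c(G/H)$ is the complexity of $G/H$.
\end{lemma}

\begin{proof}
For an orbit $\OO$ meeting $\h^\perp$, put
\[
Y_\OO:=\{(\lie b,\xi):\lie b\in\calB,\ \xi\in\lie b\cap\OO\cap\h^\perp\}.
\]
Fact \ref{fact:Springer} gives $\dim Y_\OO=\nu+\dim(\OO\cap\h^\perp)-\frac12\dim\OO$.

Let $\calB_j$ be the union of the $H$-orbits of codimension $j$ in $\calB$. For $\lie b\in\calB_j$ we have $\dim(\lie b^\perp\cap\h^\perp)=j$. The fiber of $Y_\OO$ over $\lie b$ lies in finitely many cosets of $\lie b^\perp\cap\h^\perp$. The union of these fibers over the finitely many nilpotent orbits is exactly $\lie b^\perp\cap\h^\perp$. Hence
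\[
c(G/H)=\max_j\bigl(\dim\calB_j-(\nu-j)\bigr).
\]
This is the modality of the action of $H$ on $G/B$. It equals the modality of $H\times B$ on $G$, and so that of $B$ on $G/H$. By Vinberg's theorem \cite{Vi}, the modality of $B$ on an irreducible $G$-variety is its complexity.
\end{proof}

\subsection{Solvable subgroup attached to a linear form}

For arbitrary $G$, the following subgroups take the place of Borel subgroups.

\begin{proposition}\label{prop:Solvable}
For every $\chi\in\g^*$ there exists a connected solvable closed subgroup $P\subset G$ such that
\begin{enumerate}
\item[\upshape(a)] $\chi([\p,\p])=0$;
\item[\upshape(b)] $\chi+\p^\perp$ meets only finitely many coadjoint orbits;
\item[\upshape(c)] $\dim(\OO\cap(\chi+\p^\perp))\le\frac12\dim\OO$ for every coadjoint orbit $\OO$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $G$ is reductive, take a Borel subgroup whose Lie algebra contains $\chi$ and apply Fact \ref{fact:Springer}. Otherwise we argue by induction on $\dim G$. Below, $A$ denotes a commutative unipotent closed normal subgroup of $G$.

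\emph{Case 1: $\eta:=\chi|_{\lie a}$ is not $G$-invariant for some $A$.} Let $G_1\supset A$ be the identity component of the stabilizer of $\eta$. Put $s:=\dim G-\dim G_1>0$, and let $r\colon\g^*\to\g_1^*$ be the restriction. By induction there is a subgroup $P\subset G_1$ for $r(\chi)$. We may replace $P$ with $PA$. Indeed, (a) is kept because $\eta([\g_1,\lie a])=0$, and the affine space in (b) and (c) only becomes smaller. Now every element of $\chi+\p^\perp$ restricts to $\eta$ on $\lie a$.

Let $\xi\in\g^*$ restrict to $\eta$. For $x\in\lie a$ we have $(\ad x)^2=0$, so $\exp(x)\xi=\xi-\eta([x,\cdot\,])$. The forms $\eta([x,\cdot\,])$ fill out $\g_1^\perp$, and hence $A\xi=\xi+\g_1^\perp$. Writing $\OO_1:=G_1r(\xi)$, we get $G_1\xi=r^{-1}(\OO_1)$. The stabilizer of $\xi$ in $G$ also fixes $\eta$, so
\[
\dim G\xi=s+\dim G_1\xi=2s+\dim\OO_1.
\]
By (b) and (c) for $G_1$, the space $\chi+\p^\perp$ is covered by finitely many sets $r^{-1}(\OO_1)$, and it meets each in dimension at most $s+\frac12\dim\OO_1$. This gives (b) and (c) for $G$.

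\emph{Case 2: $\chi|_{\lie a}=0$ for some non-trivial $A$.} Apply the induction hypothesis to $G/A$ and take the inverse image of the resulting subgroup.

\emph{Case 3: neither of the above holds.} For each non-trivial $A$ the form $\chi|_{\lie a}$ is invariant, so its kernel is an ideal and must be zero. Thus $\dim A=1$ and $A$ is central in $G$. Let $U$ be the unipotent radical of $G$. Every commutative characteristic ideal of $\lie u$ has dimension at most one. By \cite[4.6.2]{Di}, $\lie u$ is a Heisenberg algebra, possibly of dimension one. Its center $\lie z$ is central in $\g$, and $\chi|_{\lie z}\neq0$.

Write $G=M\ltimes U$ with $M$ reductive, and $\lie u=V\oplus\lie z$ with $V$ stable under $M$. Then $\omega(v,w):=\chi([v,w])$ is an $M$-invariant symplectic form on $V$. For $\zeta\in\lie m^*$, let $\tilde\zeta\in\g^*$ be the extension which is zero on $V$ and agrees with $\chi$ on $\lie z$.

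Consider the forms which agree with $\chi$ on $\lie z$. The element $\exp(v)$, $v\in V$, translates their restrictions to $V$ by $-\omega(v,\cdot\,)$. So each of them can be written uniquely as $\exp(v)\tilde\zeta$. Their $G$-orbits are the sets $\exp(V)\widetilde{\OO}_M$, where $\OO_M$ is an $M$-orbit in $\lie m^*$. Such a set has dimension $\dim V+\dim\OO_M$.

After conjugation we may assume $\chi=\tilde\zeta$. Choose a Borel subgroup $B\subset M$ for $\zeta$ as in the reductive case. By the Borel fixed point theorem there is a $B$-stable Lagrangian subspace $\ell\subset V$. Then $P:=B\exp(\ell\oplus\lie z)$ satisfies (a), and so $\chi+\p^\perp$ is $P$-stable. Its elements vanish on $\ell$, and $\exp(\ell)$ acts simply transitively on the annihilator of $\ell$ in $V^*$. Consequently
\[
\chi+\p^\perp=\{\exp(v)\tilde\zeta':v\in\ell,\ \zeta'\in\zeta+\lie b^\perp\}.
\]
Since $\dim\ell=\frac12\dim V$, (b) and (c) follow from the reductive case.
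\end{proof}

\begin{corollary}\label{cor:Sigma}
Let $P$ be as in Proposition \ref{prop:Solvable}, and $H\subset G$ a connected closed subgroup. Then the variety
\[
\Sigma:=\{(g,\xi)\in G\times\g^*:\xi\in\h^\perp,\ g\xi\in\chi+\p^\perp\}
\]
has dimension at most $\dim G+c(G/H)$.
\end{corollary}

\begin{proof}
By (b), the coordinate $\xi$ lies in one of finitely many orbits $\OO$. The corresponding part of $\Sigma$ maps to $(\OO\cap\h^\perp)\times(\OO\cap(\chi+\p^\perp))$ by $(g,\xi)\mapsto(\xi,g\xi)$. The fibers have dimension $\dim G-\dim\OO$. Now use (c).
\end{proof}

\section{Upper bound of multiplicities}

We first count the solutions of a system of differential equations modulo $p$, and then realize $L^\h$ as a space of solutions.

\subsection{Crystalline differential operators}

Let $X$ be a smooth affine scheme of relative dimension $n$ over a ring. Its ring $\calD$ of crystalline differential operators is generated by functions and vector fields, subject to the usual module and commutation relations. The order filtration satisfies $\gr\calD=\calO(T^*X)$. We write $\sigma$ for the principal symbol.

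\begin{fact}[{\cite[Lemma 1.3.2 and Theorem 2.2.3]{BMR}}]\label{fact:Azumaya}
Let the base be an algebraically closed field $k$ of characteristic $p$. The center $\calZ$ of $\calD$ is isomorphic to the $k$-algebra of $p$-th powers in $\calO(T^*X)$. The isomorphism sends $f^p$ to $f^p$ for a function $f$, and $\partial^p-\partial^{[p]}$ to $\sigma(\partial)^p$ for a vector field $\partial$. The ring $\calD$ is an Azumaya algebra of rank $p^{2n}$ over $\calZ$. In particular, every simple $\calD$-module has dimension $p^n$.
\end{fact}

The support over $\calZ$ of a finitely generated $\calD$-module $Q$ may thus be regarded as a closed subset of $T^*X$. It is called the $p$-support, and we denote it by $\supp Q$.

\begin{lemma}\label{lem:Solutions}
Let the base be a finitely generated domain $R$, and let $Q$ be a cyclic left $\calD$-module. After inverting a non-zero element of $R$, there is a constant $C$ with the following property. For every homomorphism from $R$ to an algebraically closed field $k$ of characteristic $p>0$ with $Q_k\neq0$, and every simple $\calD_k$-module $S$,
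\[
\dim\Hom_{\calD_k}(Q_k,S)\le C\cdot p^{\dim\supp Q_k-n}.
\]
\end{lemma}

\begin{proof}
Give $Q$ the quotient filtration. Then $B:=\gr Q$ is a quotient algebra of $\gr\calD$. Choose generators $z_1,\dots,z_s$ of the $R$-algebra $\gr\calD$, each of degree $0$ or $1$. Filter $B$ a second time by the degree in the $z_j$.

By generic freeness we may assume that $B$, and its associated graded algebra for the second filtration, are free over $R$. The graded pieces of both filtrations are then flat, so both filtrations commute with base change. Thus $\gr Q_k=B_k$, and the dimension $h(t)$ of the span in $B_k$ of the monomials of degree at most $t$ in the $z_j$ does not depend on $k$. Hence the Krull dimension $d$ of $B_k$ does not depend on $k$, and $h(t)\le C_1t^d$ for $t\ge1$.

We claim that $d\le\dim\supp Q_k$. Let $J\subset\calZ$ be the annihilator of $Q_k$. Since $\gr\calZ$ contains all $p$-th powers, $B_k$ is a finite module over $\gr(\calZ/J)$. Elements of $\calZ/J$ with algebraically independent symbols are algebraically independent. So $d\le\dim\gr(\calZ/J)\le\dim\calZ/J$, as claimed.

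Let $m$ be the dimension of the Hom space, and $\lie n\subset\calZ$ the maximal ideal annihilating $S$. Since $S$ is simple with endomorphism ring $k$, a basis of the Hom space defines a surjection $Q_k/\lie nQ_k\to S^{\oplus m}$. For each $j$, the ideal $\gr\lie n$ contains an element $z_j^p-a_j$ with $a_j\in k$. Hence $\gr(Q_k/\lie nQ_k)$ is spanned by the monomials in the $z_j$ with all exponents less than $p$. We obtain
\[
m\,p^n\le h(sp)\le C_1s^dp^d.\qedhere
\]
\end{proof}

\subsection{Matrix coefficients}

Take $X=G$. For $x\in\g$, let $R_x$ and $L_x$ be the left-invariant and the right-invariant vector fields with value $x$ at the identity. They generate right and left translations, respectively. We identify $T^*G$ with $G\times\g^*$ so that
\[
\sigma(R_x)(g,\xi)=\xi(x),\qquad\sigma(L_x)(g,\xi)=(g\xi)(x).
\]
For closed subgroups $H,P\subset G$ and $\lambda\in\p^*$, put
\[
Q(\lambda):=\calD\Big/\Bigl(\sum_{x\in\h}\calD R_x+\sum_{y\in\p}\calD\,(L_y-\lambda(y))\Bigr).
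\]

\begin{lemma}\label{lem:Coefficients}
Let the base field $k$ have characteristic $p$. Let $L$ be a simple $U_\chi(\g)$-module and $\varphi\in L^*$ a non-zero form with $\varphi(yv)=\lambda(y)\varphi(v)$ for $y\in\p$ and $v\in L$.
\begin{enumerate}
\item There is a simple $\calD$-module $S$ such that $L^\h$ embeds in $\Hom_\calD(Q(\lambda),S)$.
\item The set $\supp Q(\lambda)$ is contained in the variety $\Sigma$ defined as in Corollary \ref{cor:Sigma}.
\end{enumerate}
\end{lemma}

\begin{proof}
The fields $R_x$ identify $\calD$ with $\calO(G)\otimes U(\g)$. Let $I_e\subset\calO(G)$ be the ideal of the identity. Then $\calD/I_e\calD\simeq U(\g)$ is a right $\calD$-module, on which $R_x$ acts by $u\mapsto ux$. The field $L_y$ commutes with all $R_x$, and $L_y-R_y\in I_e\calD$. So $L_y$ acts by $u\mapsto yu$.

The elements $R_x^p-R_{x^{[p]}}$ are central in $\calD$. Hence $U_\chi(\g)$ is a quotient of this right module. Its dual $S:=U_\chi(\g)^*$ is a left $\calD$-module of dimension $p^{\dim G}$, and is simple by Fact \ref{fact:Azumaya}.

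For $v\in L^\h$, define $f_v\in S$ by $f_v(u):=\varphi(uv)$. Then $R_xf_v=0$ for $x\in\h$, and $L_yf_v=\lambda(y)f_v$ for $y\in\p$. Thus $f_v$ determines a homomorphism $Q(\lambda)\to S$. The map $v\mapsto f_v$ is injective because $L$ is simple. This proves the first assertion.

Applying $\varphi$ to the definition of the $p$-character gives $\lambda(y)^p-\lambda(y^{[p]})=\chi(y)^p$ for $y\in\p$. So the central elements
\[
R_x^p-R_{x^{[p]}}\quad(x\in\h),\qquad L_y^p-L_{y^{[p]}}-\chi(y)^p\quad(y\in\p)
\]
annihilate the generator of $Q(\lambda)$. By Fact \ref{fact:Azumaya} they correspond to the $p$-th powers of the functions $\xi(x)$ and $(g\xi-\chi)(y)$. These functions define $\Sigma$.
\end{proof}

\begin{theorem}\label{thm:Upper}
For each $N$ there exist $p_0$ and $C$ such that $\dim L^\h\le C\cdot p^{c(G/H)}$ for every $N$-bounded pair in characteristic $p>p_0$ and every simple $\g$-module $L$.
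\end{theorem}

\begin{proof}
Suppose not. Then there are $N$-bounded pairs $(G_i,H_i)$ in characteristics $p_i>i$, and simple modules $L_i$ with $p$-characters $\chi_i$, such that
\begin{equation}\label{eq:Violation}
\dim L_i^{\h_i}>i\cdot p_i^{c(G_i/H_i)}.
\end{equation}
Let $(G,H,\chi)$ be the limit over $\KK$, and choose $P$ by Proposition \ref{prop:Solvable}. The Lie algebra $\p':=[\p,\p]$ consists of nilpotent matrices, and $\chi$ vanishes on it.

For almost all $i$, the specialization $\p'_i$ contains $[\p_i,\p_i]$, consists of nilpotent matrices, and is annihilated by $\chi_i$. When $p_i\ge N$, each $y\in\p_i'$ has $y^{[p_i]}=0$ and therefore acts nilpotently on $L_i$. By Engel's theorem $L_i/\p_i'L_i\neq0$. The commutative Lie algebra $\p_i/\p_i'$ has an eigenvector in the dual of this space. This gives $\varphi_i$ and $\lambda_i\in\p_i^*$ as in Lemma \ref{lem:Coefficients}.

Let $\lambda\in\p^*$ be the limit of the $\lambda_i$. The module $Q(\lambda)$ is defined over a finitely generated subring of $\KK$, and specializes to $Q(\lambda_i)$. By Lemmas \ref{lem:Solutions} and \ref{lem:Coefficients}, there is a constant $C$ such that
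\[
\dim L_i^{\h_i}\le C\cdot p_i^{\dim\Sigma_i-\dim G}
\]
for almost all $i$. By Fact \ref{fact:Specialization}, Corollary \ref{cor:Sigma} and \eqref{eq:cLimit}, the exponent is at most $c(G_i/H_i)$ for almost all $i$. This contradicts \eqref{eq:Violation}.
\end{proof}

\section{Divisibility of multiplicities}

In this section $k$ is algebraically closed of characteristic $p$. The size of $p$ plays no role before the last step of the proof of Theorem \ref{thm:Generic}.

\subsection{Connections with scalar $p$-curvature}

Let $F$ be a finitely generated field extension of $k$. By a \emph{connection} over $F$ we mean a finite-dimensional $F$-vector space $E$ with an integrable connection $\nabla$ relative to $k$. Its $p$-curvature is $\psi(\partial):=\nabla_\partial^p-\nabla_{\partial^p}$, where $\partial$ is a $k$-derivation of $F$.

\begin{definition}
For $\alpha\in\Omega^1_{F/k}$, a connection is \emph{of type $\alpha$} if $\psi(\partial)$ is the scalar $\alpha(\partial)^p$ for every $\partial$.
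\end{definition}

The type passes to subquotients, adds under tensor products and changes sign under duality. We need Cartier's descent theorem.

\begin{fact}[{\cite[Theorem 5.1]{Ka}}]\label{fact:Cartier}
If $E$ is of type $0$, then the horizontal vectors in $E$ form a vector space of dimension $\dim_FE$ over the subfield $F^p$.
\end{fact}

Fix elements $x_1,\dots,x_n,y_1,\dots,y_n\in F$. Let $Y\subset k^{2n}$ be the variety with coordinate ring $k[x,y]$, and put $d:=\dim Y$. Choose a transcendence basis $t=(t_1,\dots,t_l)$ of $F$ over $k(x,y)$, and put
\[
\delta:=[F:k(x,y,t)]\cdot\deg Y.
\]

\begin{proposition}\label{prop:Weyl}
If $E$ is a connection of type $\sum_jy_j\,dx_j$, then $p^d$ divides $p^n\cdot\delta\cdot\dim_FE$.
\end{proposition}

\begin{proof}
We may assume $E\ne0$. Consider the algebra
\[
T:=F[s_1,\dots,s_n]/(s_1^p-y_1^p,\dots,s_n^p-y_n^p).
\]
A derivation $\partial$ of $F$ extends to $T$ by $\partial s_j=0$. Put $f:=\sum_js_jx_j$ and equip $T$ with the integrable connection $\partial-\partial(f)$. The identity $(\partial-a)^p=\partial^p-\partial^{p-1}(a)-a^p$ for $a\in T$ shows that its $p$-curvature is
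\[
-\partial(f)^p=-\sum_js_j^p\,\partial(x_j)^p=-\Bigl(\sum_jy_j\,\partial(x_j)\Bigr)^p.
\]
Hence $E\otimes_FT$ is of type $0$. By Fact \ref{fact:Cartier}, its space $E_0$ of horizontal vectors has dimension $p^n\dim_FE$ over $F^p$.

The $F$-linear operators $s_j$ and $u_j:=\partial/\partial s_j-x_j$ commute with the connection on $T$, so they act on $E_0$. They satisfy
\[
[u_i,s_j]=\delta_{ij},\quad[u_i,u_j]=[s_i,s_j]=0,\quad u_j^p=-x_j^p,\quad s_j^p=y_j^p.
\]
Thus $E_0$ is a module over the $n$-th Weyl algebra $A$ with coefficients in the field $k':=k(t_1^p,\dots,t_l^p)$. The center $\calZ=k'[u^p,s^p]$ of $A$ acts through the domain $k'[x^p,y^p]$. This domain has the same Hilbert function as $k[x,y]$. The dimension of $E_0$ over its fraction field is
\[
r:=p^n\cdot\dim_FE\cdot[F:k(x,y,t)].
\]
Let $V$ be the $k'$-span of a basis of $E_0$ over that field. Then $AV$ is a finitely generated torsion-free $k'[x^p,y^p]$-module of rank $r$.

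We compute its growth in two ways. Let $A_m$ be the Bernstein filtration of $A$, and $\calZ_m$ the filtration of $\calZ$ by the degree in $u_j^p,s_j^p$. The space $V':=A_{2np}V$ generates $AV$ over $\calZ$, so
\[
\dim_{k'}\calZ_mV'\sim r\cdot\deg Y\cdot\frac{m^d}{d!}\qquad(m\to\infty).
\]
On the other hand, $\gr(AV)$ is a finitely generated graded module over the polynomial ring $\gr A$. So $\dim_{k'}A_mV\sim e\,m^{d'}/d'!$ for some integers $d'\ge0$ and $e>0$. The inclusions
\[
A_{pm}V\subset\calZ_mV'\subset A_{pm+2np}V
\]
give $d'=d$ and $e\,p^d=r\cdot\deg Y=p^n\cdot\delta\cdot\dim_FE$.
\end{proof}

\subsection{Connection on multiplicity spaces}

Let $H\subset G\subset\GL_N(k)$ be closed subgroups and $(\rho,L)$ a finite-dimensional $U_\chi(\g)$-module. For a point $g\in G(F)$, the twist $L^g$ is a $\g$-module structure on $F\otimes L$. We put $\alpha_g:=\chi(g^{-1}dg)\in\Omega^1_{F/k}$.

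\begin{lemma}\label{lem:Connection}
For every $j\geq 0$, the Lie algebra cohomology $H^j(\h,L^g)$ carries a connection of type $\alpha_g$.
\end{lemma}

\begin{proof}
Put $\theta_\partial:=g^{-1}\partial(g)\in F\otimes\g$, and define $\nabla_\partial:=\partial+\rho(\theta_\partial)$ on $F\otimes L$. For $\theta\in F\otimes\g$ we have
\[
[\partial,\rho(\theta)]=\rho(\partial\theta),\qquad\rho(\theta)^p=\rho(\theta^{[p]})+\chi(\theta)^p.
\]
Hence the curvature of $\nabla$ has the form $\rho(\kappa(\partial,\partial'))$. By Jacobson's formula for the $p$-th power of a sum, the $p$-curvature has the form $\chi(\theta_\partial)^p+\rho(\kappa'(\partial))$. The elements $\kappa(\partial,\partial')$ and $\kappa'(\partial)$ of $F\otimes\g$ depend on neither $L$ nor $\chi$.

To compute them, take the faithful module $k^N$, whose $p$-character is zero. There $\nabla_\partial=g^{-1}\circ\partial\circ g$, so $\kappa=\kappa'=0$. Thus $F\otimes L$ is a connection of type $\alpha_g$.

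For $y\in\g$ we have $\partial(\Ad(g^{-1})y)=-[\theta_\partial,\Ad(g^{-1})y]$. This says that $\nabla_\partial$ commutes with the action of $y$ on $L^g$. The Chevalley--Eilenberg complex of $\h$ with coefficients in $L^g$ is therefore a complex of connections of type $\alpha_g$.
\end{proof}

\subsection{Generic multiplicities}

Let $W$ be an irreducible component of
\[
W_\chi:=\{g\in G:g\chi\in\h^\perp\},
\]
and put
\[
c(W):=\dim W-\dim G+\tfrac12\dim G\chi.
\]
The orbit map $G\to G\chi$ is flat, with fibers of dimension $\dim G-\dim G\chi$. So for $\chi\in\h^\perp$ we have
\begin{equation}\label{eq:cW}
\max_{W\ni e}c(W)=\dim_\chi(G\chi\cap\h^\perp)-\tfrac12\dim G\chi.
\end{equation}

\begin{theorem}\label{thm:Generic}
For each $N$ there exists $p_0$ with the following property. Let $(G,H)$ be an $N$-bounded pair in characteristic $p>p_0$, $\chi\in\g^*$, and $W$ an irreducible component of $W_\chi$. Then for every finite-dimensional $U_\chi(\g)$-module $L$ and every $j\ge0$, the number
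\[
m:=\min_{g\in W}\dim H^j(\h,L^g)
\]
satisfies $v_p(m)\ge c(W)$.
\end{theorem}

\begin{proof}
Put $n:=\dim G$ and $F:=k(W\times W)$. Let $a,b\in G(F)$ be the points given by the two projections. By semicontinuity, $H^j(\h,L^a)$ and $H^j(\h,L^b)$ have dimension $m$ over $F$. By Lemma \ref{lem:Connection},
\[
E:=H^j(\h,L^a)\otimes_FH^j(\h,L^b)^*
\]
is a connection of dimension $m^2$ and of type $\alpha_a-\alpha_b$.

Put $g:=ab^{-1}$. Then $g^{-1}dg=\Ad(b)(a^{-1}da-b^{-1}db)$, and hence
\[
\alpha_a-\alpha_b=(b\chi)(g^{-1}dg).
\]
Choose \'etale coordinates $z_1,\dots,z_n$ on an open neighborhood $G^\circ$ of $e$ in $G$. On $G^\circ$, write the left-invariant Maurer--Cartan form as $\sum_q\vartheta_q\,dz_q$. The $\g$-valued functions $\vartheta_q$ form a basis of $\g$ at each point. The map $(a,b)\mapsto ab^{-1}$ takes the value $e$ on the irreducible variety $W\times W$, so $g\in G^\circ(F)$. We may therefore define
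\[
x_q:=z_q(g),\qquad y_q:=(b\chi)(\vartheta_q(g)).
\]
Then $E$ is of type $\sum_qy_q\,dx_q$.

The coordinates of $g$ and $b\chi$ are algebraic over $k(x,y)$. So the number $d$ in Proposition \ref{prop:Weyl} is the dimension of the image of
\[
W\times W\to G\times\g^*,\qquad(a,b)\mapsto(ab^{-1},b\chi).
\]
The fiber through $(a,b)$ consists of points $(as,bs)$ with $s\chi=\chi$. Hence
\[
d\ge2\dim W-(n-\dim G\chi)=n+2c(W).
\]
Proposition \ref{prop:Weyl} now yields
\begin{equation}\label{eq:Valuation}
v_p(\delta)+2v_p(m)\ge2c(W).
\end{equation}
The integer $\delta$ depends on $(G,\chi,W)$ and on the choices of $z$ and $t$, but not on $L$ or $j$.

It remains to see that for large $p$ these choices can be made so that $p\nmid\delta$. Otherwise there is a sequence $(G_i,H_i,\chi_i,W_i)$, with $p_i\to\infty$, for which this is impossible. Let $(G,H,\chi)$ be its limit over $\KK$. By Fact \ref{fact:Specialization}, one component $W$ of $W_\chi$ specializes to $W_i$ for almost all $i$. Choose $z$ and $t$ over $\KK$, and specialize them. By Fact \ref{fact:Specialization} again, the resulting integers $\delta_i$ are equal to one fixed positive integer for almost all $i$. Then $p_i\nmid\delta_i$ for almost all $i$, a contradiction.
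\end{proof}

\section{Multiplicities in inductions and restrictions}

We now combine Theorems \ref{thm:Upper} and \ref{thm:Generic}.

\subsection{Induction}

\begin{proof}[Proof of Theorem \ref{thm:Induction}]
The upper bound is Theorem \ref{thm:Upper}. For the lower bound, use \eqref{eq:cW} to choose $\chi$ and $W$ with $c(W)=c(G/H)$.

For each $g\in W$, the module $U_{g\chi}(\g)\otimes_{U_0(\h)}k$ is non-zero and is generated by an $\h$-invariant vector. Any simple quotient has a non-zero invariant vector, and is of the form $L^g$ for a simple $U_\chi(\g)$-module $L$. Thus $W$ is covered by the closed sets
\[
\{g\in W:(L^g)^\h\neq0\}.
\]
There are only finitely many $L$, and $W$ is irreducible, so one of these sets is all of $W$. For this $L$ and $j=0$, the number $m$ in Theorem \ref{thm:Generic} is positive. Hence $m\ge p^{c(G/H)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Spherical}]
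Suppose that $c(G_i/H_i)$ differs from the complexity for a sequence of $N$-bounded pairs with $G_i$ reductive and $p_i\to\infty$. The limit $G$ is reductive, since its unipotent radical specializes to a connected unipotent normal subgroup of $G_i$. A Borel subgroup $B$ of $G$ specializes to a Borel subgroup of $G_i$.

The complexity is determined by the smallest dimension of a stabilizer for the action of $B\times H$ on $G$. By Fact \ref{fact:Specialization} it is preserved for almost all $i$. Together with \eqref{eq:cLimit}, this contradicts Lemma \ref{lem:Complexity}. The two remaining assertions follow from Theorem \ref{thm:Induction}.
\end{proof}

\subsection{Restriction}

Let $\Delta H\subset G\times H$ be the diagonal copy of $H$. If $(G,H)$ is $N$-bounded, then $(G\times H,\Delta H)$ is $2N$-bounded. The annihilator of $\Delta\h$ consists of the pairs $(\xi,-\xi|_\h)$. The first projection identifies its intersection with the orbit of $(\chi,-\chi|_\h)$ with $Z_\chi$. Therefore $c(\chi)$ is the right hand side of \eqref{eq:cW} for this pair and this point. In particular,
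\begin{equation}\label{eq:Diagonal}
c(G,H)=c((G\times H)/\Delta H).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Restriction}]
The simple $(\g\oplus\h)$-modules are the modules $\Hom_k(L',L)$ with $L$ and $L'$ simple. Their $\Delta\h$-invariants are the spaces $\Hom_\h(L',L)$. Apply Theorem \ref{thm:Induction} and \eqref{eq:Diagonal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Divisibility}]
Put $\eta:=\chi|_\h$. The multiplicity is zero unless $L'$ has $p$-character $\eta$, so we assume this. Choose an idempotent $\varepsilon\in U_\eta(\h)$ such that $\Pi:=U_\eta(\h)\varepsilon$ is the projective cover of $L'$. For every finite-dimensional $U_\eta(\h)$-module $V$,
\[
[V:L']=\dim\Hom_\h(\Pi,V)=\dim\varepsilon V.
\]

The $(\g\oplus\h)$-module $\Hom_k(\Pi,L)$ has $p$-character $(\chi,-\eta)$. Choose a component $W$ of $W_{(\chi,-\eta)}\subset G\times H$ which contains the identity and satisfies $c(W)=c(\chi)$. For $(g,h)\in W$, the $\Delta\h$-invariants in the twist by $(g,h)$ form the space
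\[
\Hom_\h(\Pi^h,L^g)=\Hom_\h(\Pi,L^{h^{-1}g}).
\]
Since $(h^{-1}g\chi)|_\h=\eta$, its dimension is the rank of $\varepsilon$ on $L^{h^{-1}g}$.

This operator is an idempotent matrix whose entries are regular functions on the irreducible variety $W$. Its rank is therefore constant, and at the identity it equals $[L|_\h:L']$. The assertion follows from Theorem \ref{thm:Generic} with $j=0$.
\end{proof}

\subsection{Examples}

\begin{example}
Let $G$ and $H$ be reductive. By \eqref{eq:Diagonal} and Corollary \ref{cor:Spherical}, $c(G,H)$ is the smallest codimension of an orbit of a Borel subgroup of $H$ in the flag variety of $G$. It is zero for $(\GL_n,\GL_{n-1})$ and $(\SO_n,\SO_{n-1})$. For these pairs, $\dim\Hom_\h(L',L)$ is bounded in terms of $n$ alone, for all $p$-characters.

Now let $G$ be simple of rank $r$, with $\nu$ positive roots. Three Borel subgroups in general position have finite intersection, so $c(G\times G,\Delta G)=3\nu-\dim G=\nu-r$. For large $p$, the maximum of $\dim\Hom_\g(L_3,L_1\otimes L_2)$ over all simple modules thus lies between $p^{\nu-r}$ and $Cp^{\nu-r}$.
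\end{example}

\begin{example}\label{ex:constant}
Let $G=\SL_2$ with standard basis $e,h,f$ of $\g$, and let $H$ be the unipotent subgroup with $\h=ke$. Then $c(G/H)=c(G,H)=0$. Take $\chi(e)=\chi(h)=0$ and $\chi(f)=1$. For $p>2$, the baby Verma module $L$ generated by a highest weight vector $v$ of weight $0$ is simple. Both $v$ and $fv$ are annihilated by $e$, so $\dim L^\h\ge2$. Hence $C=1$ is impossible in Theorems \ref{thm:Induction} and \ref{thm:Restriction}.
\end{example}

\begin{example}\label{ex:special}
Let $H$ be the additive group of $2\times2$ matrices, and $G=\SL_2\ltimes H$ with the action by left multiplication. If $\chi|_\h$ is an invertible matrix, then $\dim G\chi=6$ and $\dim Z_\chi=3$, so $c(\chi)=0$. If $\chi\neq0$ vanishes on $\h$, then $Z_\chi=G\chi$ has dimension $2$, so $c(\chi)=1$. The second value accounts for the simple modules of dimension $p$ on which $\h$ acts trivially.
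\end{example}

\begin{thebibliography}{99}

\bibitem{AA} A. Aizenbud and N. Avni, \emph{Bounds on multiplicities of spherical spaces over finite fields}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem{AG} A. Aizenbud and D. Gourevitch, \emph{Finite multiplicities beyond spherical spaces}, Int. Math. Res. Not. (2024).

\bibitem{BB} R. Bezrukavnikov and A. Braverman, \emph{Geometric Langlands correspondence for $\mathcal D$-modules in prime characteristic: the $\GL(n)$ case}, Pure Appl. Math. Q. \textbf{3} (2007).

\bibitem{BL} R. Bezrukavnikov and I. Losev, \emph{On dimension growth of modular irreducible representations of semisimple Lie algebras}, in: Lie groups, geometry, and representation theory, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem{BMR} R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008).

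\bibitem{Bi} T. Bitoun, \emph{On the $p$-supports of a holonomic $\mathcal D$-module}, Invent. Math. \textbf{215} (2019).

\bibitem{CT} M. Chaffe and L. Topley, \emph{Modular representations of truncated current Lie algebras}, arXiv:2311.08208.

\bibitem{CGi} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Spectrum and multiplicities for restrictions of unitary representations in nilpotent Lie groups}, Pacific J. Math. \textbf{135} (1988).

\bibitem{Di} J. Dixmier, \emph{Enveloping algebras}, Grad. Stud. Math. 11, Amer. Math. Soc., 1996.

\bibitem{Du} M. Duflo, \emph{Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques}, Acta Math. \textbf{149} (1982).

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES \textbf{24} (1965) and \textbf{28} (1966).

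\bibitem{Ka} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem{KO} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. \textbf{248} (2013).

\bibitem{Ko} M. Kontsevich, \emph{Holonomic $\mathcal D$-modules and positive characteristic}, Jpn. J. Math. \textbf{4} (2009).

\bibitem{MST} B. Martin, D. Stewart, A. Tikaradze and L. Topley, \emph{A proof of the first Kac--Weisfeiler conjecture in large characteristics}, Represent. Theory \textbf{23} (2019); arXiv:1810.12632.

\bibitem{Pr} A. Premet, \emph{Irreducible representations of Lie algebras of reductive groups and the Kac--Weisfeiler conjecture}, Invent. Math. \textbf{121} (1995).

\bibitem{PS} A. Premet and S. Skryabin, \emph{Representations of restricted Lie algebras and families of associative $\mathcal L$-algebras}, J. Reine Angew. Math. \textbf{507} (1999).

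\bibitem{Sh} S. Shechter, \emph{Bounds on multiplicities of spherical spaces over finite fields -- the general case}, preprint.

\bibitem{Sim} \emph{Simple modules of restricted Lie algebras}, preprint (2026), arXiv:2612.08351.

\bibitem{St} R. Steinberg, \emph{On the desingularization of the unipotent variety}, Invent. Math. \textbf{36} (1976).

\bibitem{Vi} \`E. B. Vinberg, \emph{Complexity of actions of reductive groups}, Funct. Anal. Appl. \textbf{20} (1986).

\bibitem{KW} B. Yu. Weisfeiler and V. G. Kac, \emph{On irreducible representations of Lie $p$-algebras}, Funct. Anal. Appl. \textbf{5} (1971).

\end{thebibliography}

\end{document}
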